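\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\eps}{\varepsilon}
\newcommand{\negl}{\mathrm{negl}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\title[Singular sets of geodesics]{Infinite geodesics and singular sets of geodesics in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the possible singular sets of sub-Riemannian Carnot geodesics. In a single Carnot group, every closed nowhere dense set of times is the set of discontinuities of the velocity of some geodesic. In particular, a geodesic may fail to be $C^1$ on a set of almost full measure, and Sussmann's theorem on regularity on an open dense set is optimal. The proof constructs an infinite geodesic that leaves a line and returns to it, and shows that small copies of this detour can be glued together in any order without losing minimality.
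\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Geodesics of sub-Riemannian Carnot groups of step 2 are rigid at both small and large scales. They are smooth, and the infinite ones are lines \cite{Kis}. The latter statement was extended by Hakavuori \cite{Hak} to strictly convex sub-Finsler norms, and it fails already in step 3 \cite{AS}. The two scales are linked by the fact that blowups of geodesics are infinite geodesics. This link is one of the main tools in the regularity problem for sub-Riemannian geodesics \cite[Section~10.1]{Mon}.

In arbitrary step, it is known that geodesics have no corners \cite{HL16}, that they have a line among their tangents at each point \cite{MPV}, and that sufficiently many iterated blowups always produce a line \cite{HL23}. Continuity of the velocity has been proved under restrictions on the rank, step or dimension \cite{BCJPS,BFPR}. The strongest general result concerns partial regularity: by a theorem of Sussmann \cite{Sus}, an arclength parametrized minimizer of a real-analytic sub-Riemannian metric is real-analytic on an open dense set of times.

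Non-smooth geodesics were found only recently. The first example \cite{CJMRSSS} is singular at an endpoint. Interior singularities were obtained in \cite{RSS}, and \cite{CLN} gives Carnot geodesics whose velocity is merely H\"older continuous. These examples are $C^1$ and have finitely many singular times. They leave room for a theorem stating that the singular set of a geodesic is finite, or countable, or at least of measure zero.

The goal of this paper is to show that no such theorem exists, even if the only regularity asked for is continuity of the velocity. The main result is the following:

\begin{theorem}\label{thm:main}
There exists a sub-Riemannian Carnot group $G$ with the following property. For every closed nowhere dense set $K\subset[0,1]$, there is an everywhere differentiable geodesic $\gamma\colon[0,1]\to G$ whose derivative is discontinuous exactly at the points of $K$.
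\end{theorem}

Any free Carnot group of rank 5 and sufficiently large step may be taken as $G$. No attempt is made to optimize the rank or the step. The discontinuities cannot be removed by changing the derivative on a null set.

Define the \emph{singular set} of a geodesic as the complement of the largest relatively open set of times on which it is $C^1$. Together with Sussmann's theorem, Theorem~\ref{thm:main} gives a complete description of these sets.

\begin{corollary}\label{cor:main}
A subset of $[0,1]$ is the singular set of a geodesic in some sub-Riemannian Carnot group if and only if it is closed and nowhere dense. In particular, the singular set may have measure arbitrarily close to $1$.
\end{corollary}

This also gives a negative answer to the question of $C^1$ regularity, which is stated as open in \cite{RSS,CLN}. The source of the singularities is an infinite geodesic that violates the linearity of \cite{Kis,Hak} only on a bounded interval.

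\begin{theorem}\label{thm:infinite}
There exist a sub-Riemannian Carnot group of rank 2 and an infinite geodesic in it that is not a line, but whose horizontal projection follows a single line outside a bounded interval of times.
\end{theorem}

The difficulty in Theorem~\ref{thm:main} is that the endpoint of a curve carries only finitely many real numbers, so it cannot record the set $K$. The proof therefore produces an infinite dimensional family of curves that are all minimizing for the same reason. Each is a line into which countably many small \emph{units} have been inserted at arbitrary places. A unit consists of a flat \emph{arch} followed by a much smaller copy of the bump of Theorem~\ref{thm:infinite}. The arch records the length of the unit in an iterated integral. It will be shown that any curve collecting the same record has to pay for the corresponding arches and bumps.

Several ingredients have precedents. Confining a competitor by the vanishing integral of a square, and estimating the peak of the integrand, goes back to \cite{Mon94,LS}, and underlies \cite{CJMRSSS,RSS}. Calibrations that depend on the competitor, and hierarchies of primitives of a constraint, appear in \cite{CLN}. The identity \eqref{eq:pythagoras} is the standard device of Pythagorean hodographs \cite{FS}.

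\subsection{Structure of the paper}

Section~\ref{sec:prelim} translates minimality into a statement about paths in Euclidean space. It also shows that a path which seldom moves backwards can be replaced by a graph with very small error. Section~\ref{sec:arches} introduces arches, the polynomial equations that detect them, and their calibrations.

Section~\ref{sec:bump} contains the proof of Theorem~\ref{thm:infinite}, together with a version that is stable under errors in the endpoints. Section~\ref{sec:chains} is the core of the paper, and proves that all chains of small units are minimizing. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are deduced in Section~\ref{sec:conclusion}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Geodesics and iterated integrals}

A \emph{geodesic} is an isometric embedding of an interval, and it is \emph{infinite} if the interval is $\RR$. A \emph{path} is a Lipschitz map $\gamma\colon[0,L]\to\RR^r$ with $\gamma(0)=0$. The free Carnot groups of rank $r$ carry the sub-Riemannian metric induced by the Euclidean norm of $\RR^r$. A path has a unique horizontal lift starting from the identity, and the lift has the same length.

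\begin{definition}
A \emph{polynomial functional} is a rule that assigns to each path a function on $[0,L]$, and that is obtained from the constants by finitely many sums, products, and integrations $\Phi\mapsto\int_0^s\Phi\,d\gamma_i$. Its \emph{terminal value} is its value at $L$.
\end{definition}

\begin{lemma}\label{lem:lift}
Let $\mathcal F$ be a finite set of polynomial functionals. In every free Carnot group of rank $r$ and sufficiently large step, the following holds. If $\gamma$ is a unit speed path and no shorter path has the same terminal values for all the functionals in $\mathcal F$, then the lift of $\gamma$ is a geodesic.
\end{lemma}

\begin{proof}
By the shuffle identity \cite{Ree}, every polynomial functional is a linear combination of iterated integrals. The iterated integrals of order at most $S$ are determined by the endpoint of the lift to the free group of step $S$ \cite{Chen}. Hence for large $S$, paths whose lifts have the same endpoint have the same terminal values.
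\end{proof}

\subsection{Slack and backward variation}

The first coordinate of a path is denoted by $t$ and is called the \emph{clock}. The parameter of the path is $s$, and $u$ is used for a free real variable.

\begin{definition}
The \emph{slack} and the \emph{backward variation} of a path are
\[
D(\gamma)=\int_0^L(\abs{\dot\gamma}-\dot t)\,ds,\qquad B(\gamma)=\int_0^L\dot t^-\,ds,
\]
where $\dot t^-=\max(-\dot t,0)$.
\end{definition}

Both quantities are additive under concatenation, and $B\le D/2$. Among paths with the same $t(L)$, minimizing length is the same as minimizing slack. Note also that
\begin{equation}\label{eq:order}
t(s')\ge t(s)-B(\gamma)\qquad\text{whenever }s'\ge s.
\end{equation}

For a function $y$ on $[0,L]$, write $Iy(s)=\int_0^sy\,dt$. If $Y=I^ky$, then its \emph{formal derivatives} are $Y^{(j)}=I^{k-j}y$ for $0\le j\le k$. The notation $Y',Y'',Y'''$ is used in the same sense.

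\subsection{Replacing a path by a graph}

\begin{lemma}\label{lem:graph}
Let $\gamma$ be a path with $B(\gamma)\le b\le1$, and let $T=t(L)$. Let $k\geq 2$, let $\abs y\le\Lambda$ on $[0,L]$, and suppose that $Y=I^ky$ satisfies $Y^{(j)}(L)=0$ for all $j<k$. Define
\[
f(u)=\frac1{(k-1)!}\int_0^L(u-t)_+^{k-1}\,y\,dt.
\]
Then $f\in C^{k-2}(\RR)$ is supported in $[-b,T+b]$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item\label{it:point} For $j\le k-2$, we have $\abs{f^{(j)}(t(s))-Y^{(j)}(s)}\le4\Lambda b^{k-j}$ for all $s$, and $\abs{f^{(j)}}\le4\Lambda b^{k-j}$ outside $(0,T)$.
\item\label{it:dual} For $\varphi\in C_c^\infty(\RR)$, we have $\int_0^L\varphi(t)y\,dt=(-1)^k\int_\RR\varphi^{(k)}f\,du$.
\item\label{it:int} Let $\Phi$ be a polynomial without constant term in finitely many such functions $Y^{(j)}$, possibly with different $y$ and $k$. Suppose they are all bounded by $\Lambda$ and satisfy $k-j\ge\ell\ge2$. Let $\Phi_*$ be obtained from $\Phi$ by replacing each $Y^{(j)}$ with the corresponding $f^{(j)}$. Then
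\[
\abs{\int_0^L\Phi\,dt-\int_\RR\Phi_*\,du}\le Cb^{\ell+1},
\]
where $C$ depends only on $\Phi$ and $\Lambda$.
\end{enumerate}
\end{lemma}

The function $f$ will be called the \emph{profile} of $Y$.

\begin{proof}
Cauchy's formula for repeated integration holds along the path:
\[
Y^{(j)}(s)=\frac1{(k-j-1)!}\int_0^s(t(s)-t)^{k-j-1}y\,dt,\qquad j<k.
\]
At $s=L$ it shows that $\int_0^Lt^iy\,dt=0$ for $i<k$. Since $t$ takes values in $[-b,T+b]$, the claim about the support follows. Prolong the path at both ends by unit segments in the positive direction of the clock, and let $y=0$ on them. This changes neither $f$ nor $B$, and every $Y^{(j)}$ vanishes on the new segments.

The difference $f^{(j)}(t(s))-Y^{(j)}(s)$ is an integral over the sets
\[
\{s'<s:t(s')>t(s)\}\quad\text{and}\quad\{s'>s:t(s')<t(s)\}.
\]
On each of them $\abs{t-t(s)}\le b$, and the total variation of $t$ is at most $2b$. This proves \ref{it:point}, the second estimate being the case of the new segments. Claim \ref{it:dual} follows from Fubini's theorem.

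Both of the above sets are empty if $t(s)$ is at once the maximum of $t$ before $s$ and the minimum of $t$ after $s$. The total variation of $t$ on the set of all other times $s$ is at most $4b$. Hence $\int\abs{\Phi-\Phi_*(t)}\,\abs{dt}\le Cb^{\ell+1}$. On the prolonged path $\int\Phi_*(t)\,dt=\int_\RR\Phi_*\,du$, which proves \ref{it:int}.
\end{proof}

The next lemma allows a constraint to be localized.

\begin{lemma}\label{lem:weak}
Let $\omega=\sum_i\Phi_i\,d\gamma_i$, where the $\Phi_i$ are polynomial functionals. Let $Z(s)=\int_0^s\omega$ and $m\ge2$. Suppose that a path of length at most $1$ satisfies $B(\gamma)\le b\le1$ and
\begin{equation}\label{eq:weakhyp}
I^jZ(L)=0\quad\text{for }0\le j\le m,\qquad\int_0^L(I^mZ)^2\,dt=0.
\end{equation}
Then for every $\varphi\in C_c^\infty(\RR)$,
\[
\abs{\int_0^L\varphi(t)\,\omega}\le Cb^{m/2}\sup\abs{\varphi^{(m+1)}},
\]
where $C$ depends only on $\omega$ and $m$.
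\end{lemma}

\begin{proof}
Polynomial functionals are uniformly bounded on paths of length at most $1$. By Lemma~\ref{lem:graph}\ref{it:int}, the profile $f$ of $I^mZ$ satisfies $\int f^2\le Cb^{m+1}$. By Lemma~\ref{lem:graph}\ref{it:dual},
\[
\int\varphi(t)\,\omega=-\int\varphi'(t)Z\,dt=(-1)^{m+1}\int\varphi^{(m+1)}f\,du.
\]
Since $f$ is supported in $[-2,2]$, the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Arches}\label{sec:arches}

In this section, let $k$ be a large integer and let $b>0$ be small depending on $k$. Set
\[
n=2k+2,\qquad\eps=b^3,\qquad\rho=\eps^{1/n}.
\]
Since $k$ is large, $\rho\ge b^{1/4}$. The notation $X\lesssim Y$ means $X\le CY$, where $C$ may depend on fixed data such as $k$, but not on $b$ or on the path.

A quantity is called \emph{negligible}, and is written $\negl$, if its absolute value is $\lesssim b^{k/4-c}$ with $c$ an absolute constant. A negligible quantity remains negligible when divided by a fixed power of $\eps$. This will be done a number of times that does not depend on $k$. Hence by the choice of $k$, all negligible quantities can be made smaller than any prescribed power of $b$.

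\subsection{The equations of an arch}

\begin{definition}
Let $a\in\RR$ and $g\ne0$. The \emph{arch} with parameters $(a,g)$ is the function
\[
q(u)=g\,x(1-x),\qquad x=\frac{u-a}g\in[0,1],
\]
defined on the interval with endpoints $a$ and $a+g$.
\end{definition}

If $g<0$, then $q\le0$ and $a$ is the right endpoint. For either sign,
\[
q'=1-2x,\qquad q''=-2/g,\qquad q'^2-2qq''=1.
\]
Consider the differential polynomials
\begin{align*}
F_1(v)&=n^2v^2v'''-3n(n-1)vv'v''+(n-1)(2n-1)v'^3,\\
H(v)&=n^{-2}\big((2n-1)v'^2-2nvv''\big),\\
F_2(v)&=H(v)^{n/2}-v^{n-1},\\
F_3(v)&=\big(nvv''-(n-1)v'^2\big)^n-(2n^2)^nv^{2n-1}.
\end{align*}
Where $v\ne0$, put $p=\abs v^{1/n}$ and $\Delta=p'^2-2pp''$. Direct differentiation gives
\begin{equation}\label{eq:identities}
\begin{aligned}
\abs{F_1(v)}&=n^3\abs v^{3-1/n}\abs{p'''},& H(v)&=p^{2n-2}\Delta,\\
F_2(v)&=\abs v^{n-1}(\Delta^{n/2}-\sgn v),& F_3(v)&=n^{2n}\abs v^{2n-1}\big((p'')^n-2^n\sgn v\big).
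\end{aligned}
\end{equation}
Thus every arch satisfies $F_1(q^n)=F_2(q^n)=0$ and $H(q^n)=q^{2n-2}$. If $g=1$, then also $F_3(q^n)=0$.

It is essential that the degree of $F_1$ does not grow with $k$. Indeed, \eqref{eq:identities} gives the implication
\begin{equation}\label{eq:parabola}
F_1(v)=\negl\quad\Longrightarrow\quad p'''=\negl\ \text{ on }\{\abs v>\eps\}.
\end{equation}
The hypothesis will come from the following elementary fact. If $\Phi_*$ is a Lipschitz function on $\RR$ with constant $\lesssim1$, then
\begin{equation}\label{eq:sup}
\int\Phi_*^2\lesssim b^{k-2}\quad\Longrightarrow\quad\sup\abs{\Phi_*}\lesssim b^{(k-2)/3}=\negl.
\end{equation}

\subsection{Calibration}

Let $q$ be an arch with $30\rho\le\abs g\lesssim1$. Let $\sigma$ be a smooth vector valued function on its interval, with
\begin{equation}\label{eq:slope}
\abs\sigma^2\lesssim q^n,\qquad\abs{\sigma^{(i)}}\lesssim\abs g^{-i}\quad\text{for each }i.
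\end{equation}
The function $\sigma$ is to be thought of as the slope of a reference graph. Fix a smooth $\chi_0\colon\RR\to[0,1]$ that equals $0$ on $(-\infty,4]$ and $1$ on $[5,\infty)$. Let $\chi=\chi_0(\abs q/\rho)$, extended by zero, and define
\[
(\alpha,\beta)=\frac{(1,\chi\sigma)}{\sqrt{1+\chi^2\abs\sigma^2}}.
\]
Since $\abs{q'}\le1$ and $\abs{q''}\lesssim\rho^{-1}$, we have $\abs{\beta^{(i)}}\lesssim\rho^{-i}$. In particular,
\begin{equation}\label{eq:beta}
\abs{\beta^{(i)}}\lesssim\eps^{-1/2}\qquad\text{for }i\le k+1.
\end{equation}

\begin{lemma}\label{lem:calibration}
Let $\gamma$ be an arc of a path whose clock starts to the left of $\supp\chi$ and ends to the right of it. Let $X$ be a vector formed by some of its other coordinates, and suppose that
\begin{equation}\label{eq:calhyp}
\int\beta(t)\cdot dX=\int\beta\cdot\sigma\,du+\negl.
\end{equation}
Then
\[
D(\gamma)\ge\int\Big(\sqrt{1+\abs\sigma^2}-1\Big)du-C\eps+\int\varrho\,ds,
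\]
where $\varrho=\abs{\dot\gamma}-\alpha(t)\dot t-\beta(t)\cdot\dot X$. Moreover $\varrho\ge\alpha(t)\dot t^-$.
\end{lemma}

\begin{proof}
By \eqref{eq:calhyp},
\[
D(\gamma)-\int\varrho\,ds=\int(\alpha+\beta\cdot\sigma-1)\,du+\negl.
\]
The integrand on the right is nonnegative, and equals $\sqrt{1+\abs\sigma^2}-1$ where $\chi=1$. Where $\chi\ne1$, we have $\abs\sigma^2\lesssim q^n\lesssim\eps$. This gives the first claim. The second follows from the Cauchy--Schwarz inequality when $\dot t\ge0$, and from $\beta\cdot\dot X\le\abs{\dot\gamma}$ when $\dot t<0$.
\end{proof}

\section{An infinite geodesic with a bounded detour}\label{sec:bump}

In this section, fix $k=k_0$ large enough for negligible quantities to be $\lesssim\eps$. Let $\psi=(u(1-u))^n$ on $[0,1]$. For a small parameter $\mu>0$, the \emph{bump} is the graph of $\mu\psi^{(k)}$ over $[0,1]$. Its slack is denoted by $e$, so that $0<e\lesssim\mu^2$.

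For a path $(t,y)$ in $\RR^2$, let $Y=I^ky$. Let $\mathcal M$ be the set of nonconstant monomials of degree at most $4n$ in $Y,Y',\dots,Y^{(k)}$. The \emph{state} of the path is the vector of polynomial functionals
\[
z=\big((Y^{(j)})_{0\le j\le k},\,\xi\big),\qquad\xi=(I\mathfrak m)_{\mathfrak m\in\mathcal M}.
\]
The first group of components is called the \emph{jet}. The terminal state of the bump has zero jet, and is denoted by $(0,h)$.

\subsection{Minimality of the bump}

\begin{proposition}\label{prop:bump}
If $\mu$ is small enough, then every path $\eta$ in $\RR^2$ with terminal state $(0,h)$ satisfies $D(\eta)-\frac12B(\eta)\ge e$.
\end{proposition}

\begin{proof}
The constants in this proof depend neither on $\mu$ nor on the length of $\eta$. Suppose that $\eta$ has unit speed and $D-\frac12B\le e$. Then $D\lesssim\mu^2$, so we may fix a number $b$ with $B(\eta)<b\lesssim\mu^2$.

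We first bound the normalized jet $V^{(j)}=Y^{(j)}/\mu$. Let $M_j$ and $N_j$ be the supremum norm and the $L^2(ds)$ norm of $V^{(j)}$. Let $N_{k+1}$ be the $L^2(ds)$ norm of $\dot y/\mu$. Since $\dot y^2\le2(1-\dot t)$, we have $N_{k+1}\lesssim1$. For $j\le k$, the integral $\int(V^{(j)})^2dt$ equals $\int(\psi^{(j)})^2du$, so
\[
N_j^2\le C+DM_j^2,\qquad M_j^2\le2N_jN_{j+1}.
\]
By downward induction, $M_j,N_j\lesssim1$ for all $j$.

Let $f$ be the profile of $V$. By Lemma~\ref{lem:graph}\ref{it:point}, its derivatives up to order $k-2$ are $\lesssim1$. The integrals $\int F_i(V)^2dt$ vanish for $i=1,2,3$, because they vanish on the bump. Hence by Lemma~\ref{lem:graph}\ref{it:int} and \eqref{eq:sup}, the three functions $F_i(f)$ are negligible. Similarly, $\int f^2$ and $\int f^4$ differ negligibly from $\int\psi^2$ and $\int\psi^4$, so $\max\abs f\gtrsim1$.

Let $u_0$ be a maximum point of $p=\abs f^{1/n}$. At $u_0$ we have $p'=0$ and $p''\le0$. The formulas \eqref{eq:identities} for $F_3$ and $F_2$ therefore give
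\[
f(u_0)>0,\qquad p''(u_0)=-2+\negl,\qquad p(u_0)=\tfrac14+\negl.
\]
Let $q=\frac14-(u-u_0)^2$, which is an arch with $g=1$. Let $J$ be the component of $\{f>\eps\}$ that contains $u_0$. By \eqref{eq:parabola}, $p=q+\negl$ on $J\cap[u_0-1,u_0+1]$. Since $p>\rho$ on $J$ and $p=\rho$ at its endpoints, it follows that
\[
\{q\ge2\rho\}\subset J\subset\{q>0\},\qquad f=q^n+\negl\ \text{ on }J.
\]
Moreover $J\subset(0,t(L))$ by Lemma~\ref{lem:graph}\ref{it:point}.

The function $\sigma=\mu(q^n)^{(k+1)}$ satisfies \eqref{eq:slope}, since it is divisible by $q^{n-k-1}=q^{n/2}$. By Lemma~\ref{lem:graph}\ref{it:dual} and \eqref{eq:beta},
\begin{equation}\label{eq:parts}
\int\beta(t)\,dy=(-1)^{k+1}\mu\int\beta^{(k+1)}f\,du=\int\beta\sigma\,du+\negl.
\end{equation}
For small $\mu$ we have $\alpha\ge3/4$, so Lemma~\ref{lem:calibration} gives $D\ge e+\frac34B-Cb^3$. Letting $b\downarrow B$ gives $D-\frac12B\ge e+\frac14B-CB^3$. This is at least $e$ when $\mu$ is small.
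\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Prolong the bump by the two half-lines of the $t$-axis. Every bounded arc that contains the bump has slack $e$ and terminal state $(0,h)$. By Proposition~\ref{prop:bump}, no shorter path has the same terminal state and the same terminal clock. By Lemma~\ref{lem:lift}, all these arcs lift to geodesics in one free Carnot group of rank 2.
\end{proof}

\subsection{Stability}

From now on $\mu$ is fixed as in Proposition~\ref{prop:bump}. Assign to $Y^{(j)}$ the weight $k_0+1-j$, and to $I\mathfrak m$ one plus the weight of $\mathfrak m$. Dilating a path by $w$ multiplies a component of weight $d$ by $w^d$. This action on states is denoted by $\delta_w$. Let $\kappa$ be a common multiple of all the weights $d_i$, and define
\[
\norm z=\Big(\sum_iz_i^{2\kappa/d_i}\Big)^{1/(2\kappa)}.
\]
This gauge is $\delta_w$-homogeneous and satisfies the triangle inequality.

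The state solves a system of differential equations that is driven by the path and is invariant under translations of $\xi$. Thus a path may be used to \emph{lead} from any initial state to another one. Along a path of speed at most $1$ and for any constant $\Xi$, we have $\abs{\dot z_i}\le\norm{z-(0,\Xi)}^{d_i-1}$. Consequently
\begin{equation}\label{eq:lip}
s\mapsto\norm{z(s)-(0,\Xi)}\quad\text{is Lipschitz with a universal constant.}
\end{equation}

Let $\mathcal V$ be the set of all $\Xi$ such that $(0,\Xi)$ is the terminal state of some path. Concatenation and reversal show that $\mathcal V$ is an additive group. It is invariant under dilations and contains $h$.

\begin{lemma}\label{lem:stable}
Let $z,z'$ be terminal states of paths, and let $\eta$ lead from $z$ to $z'$. Let $\Xi,\Xi'\in\mathcal V$ satisfy $\Xi'-\Xi=\delta_wh-\delta_{w'}h$ with $w,w'\ge0$. Then
\[
D(\eta)-\tfrac12B(\eta)\ge e(w-w')-C\big(\norm{z-(0,\Xi)}+\norm{z'-(0,\Xi')}\big).
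\]
\end{lemma}

\begin{proof}
We first show that every $\zeta\in\mathcal V$ is produced by a path of length $\lesssim\norm{(0,\zeta)}$. For $\zeta\in\mathcal V$ with homogeneous components $\zeta_d$, and for $\lambda_1,\dots,\lambda_\kappa>0$,
\[
\sum_i\delta_{\lambda_i}\zeta=\sum_d\Big(\sum_i\lambda_i^d\Big)\zeta_d\in\mathcal V.
\]
The first $\kappa$ power sums form a local diffeomorphism near any point with distinct coordinates. Hence differences of such elements cover a neighborhood of zero in the span of the $\zeta_d$, and they are produced by paths of bounded length. Finitely many of these spans add up to a space containing $\mathcal V$. The claim then follows by dilation.

Any jet of gauge at most $1$ can be led to the zero jet by a polynomial graph of bounded length, and this changes $\xi$ by a bounded amount. By dilation, a path of length $\lesssim\norm{z-(0,\Xi)}$ leads from $z$ to a state $(0,\Xi'')$ with $\norm{(0,\Xi''-\Xi)}\lesssim\norm{z-(0,\Xi)}$. Since $z$ is a terminal state, $\Xi''\in\mathcal V$. By the first paragraph, $z$ and $(0,\Xi)$ are therefore joined by a path of length $\lesssim\norm{z-(0,\Xi)}$. The same holds for $z'$ and $(0,\Xi')$.

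Attach these two paths to $\eta$, and then append the bump dilated by $w'$. The result leads from $(0,\Xi)$ to $(0,\Xi+\delta_wh)$. The functional $D-\frac12B$ is additive, nonnegative, and at most twice the length. On the appended bump it equals $ew'$. On the whole path it is at least $ew$, by Proposition~\ref{prop:bump} and dilation.
\end{proof}

\section{Minimality of chains}\label{sec:chains}

The bump, the state $z$, and the numbers $e$ and $\kappa$ are now fixed. In this section, Section~\ref{sec:arches} is applied with a new integer $k$, so large that negligible quantities are $\lesssim\eps^{2\kappa+1}$.

\subsection{The construction}

For an arch $q$, define
\[
\sigma_1=(q^n)^{(k+1)},\qquad\sigma_2=(q^{n-1})^{(k)}.
\]
Each of these equals $g^{k+1}$ times a polynomial in $x$ that is divisible by $(x(1-x))^{k+1}$. Therefore
\[
\sigma_3:=\tfrac12(\sigma_1^2+\sigma_2^2)=q^n\pi(x)
\]
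for a fixed polynomial $\pi$ of degree at most $n$. The vector $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ satisfies \eqref{eq:slope} when $\abs g\lesssim1$, and
\begin{equation}\label{eq:pythagoras}
\sqrt{1+\abs\sigma^2}=1+\sigma_3.
\end{equation}
Both $\int\sigma_3\,du$ and $\int q^n\,du$ are positive multiples of $\abs g^{n+1}$. Hence there is a constant $\lambda>0$ such that for every arch,
\begin{equation}\label{eq:archslack}
\int\Big(\sqrt{1+\abs\sigma^2}-1\Big)du=\lambda\int q^n\,du.
\end{equation}

Denote the coordinates of $\RR^5$ by $(t,y_0,y_1,y_2,r)$.

\begin{definition}
The \emph{unit} of size $g>0$ is the concatenation of the following two graphs over the $t$-axis.
\begin{enumerate}[label=(\roman*)]
\item Over the interval of the arch with parameters $(0,g)$, the coordinates $(y_1,y_2,r)$ have slope $\sigma$, and $y_0$ is constant.
\item Then $(t,y_0)$ traces the bump dilated by $w=g^{2n}$, and $(y_1,y_2,r)$ is constant.
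\end{enumerate}
A \emph{chain} is a unit speed path $[0,1]\to\RR^5$ that traces translates of units on an at most countable family of disjoint intervals, and has velocity $\partial_t$ at almost every other time.
\end{definition}

\begin{theorem}\label{thm:chains}
There exist $g_0>0$ and a free Carnot group of rank 5 in which every chain with units of size at most $g_0$ lifts to a geodesic.
\end{theorem}

We first list the polynomial functionals used in the proof. Let $z=(\mathrm{jet},\xi)$ be the state of the projection $(t,y_0)$, and let
\[
P=I^ky_1,\qquad A=I^{k-1}y_2,\qquad\Theta_d=c_d^{-1}I(P^{2d-1}A)\quad(1\le d\le\kappa),
\]
where $c_d=\int_0^1(x(1-x))^{2nd-1}dx$. For an arch of either sign,
\begin{equation}\label{eq:R}
c_d^{-1}\int_a^uq^{2nd-1}=g^{2nd}S_d(x),
\end{equation}
where $S_d$ is a polynomial with $S_d(0)=0$ and $S_d(1)=1$.

Along a chain, $P=q^n$ and $A=q^{n-1}$ on the arches, and both vanish at all other times. Indeed, these piecewise defined functions are $C^k$ and $C^{k-1}$ in $t$, and their top derivatives are $y_1$ and $y_2$. In the same way, the jet of $z$ vanishes outside the bumps. Over each unit, $\Theta_d$ increases by $w^d$ and $\xi$ increases by $\delta_wh$. Thus, if $d_i$ denotes the weight of $\xi_i$ and
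\[
\Theta=(h_i\Theta_{d_i})_i,
\]
then $\xi=\Theta$ at the start of every unit and at the final time. By \eqref{eq:archslack}, the slack of a chain $\gamma$ is a terminal value:
\begin{equation}\label{eq:credit}
D(\gamma)=\lambda\int P\,dt+e\,\Theta_1(1).
\end{equation}

In the interior of an arch of a chain, the quantities $x$ and $g$ are recovered by the rational expressions
\[
\mathbf x=\frac12-\frac{P'}{2nA},\qquad\mathbf g=\frac P{A\,\mathbf x(1-\mathbf x)}.
\]
Their denominators divide a constant multiple of $Q=A(n^2A^2-P'^2)$. Define
\[
R=\big(h_i\,\mathbf g^{2nd_i}S_{d_i}(\mathbf x)\big)_i,\qquad\nu=\norm{z-(0,\Theta-R)}.
\]
By \eqref{eq:R}, $\Theta-R$ is the value of $\Theta$ at the start of the unit. Hence $\nu=0$ in the interior of each arch of a chain. Fix $N$ so large that $Q^{N-1}\nu^{2\kappa}$ is a polynomial functional. Then the three polynomial forms
\[
\omega_1=F_2(P)\,dt,\qquad\omega_2=A^n\big(dr-P\pi(\mathbf x)\,dt\big),\qquad\omega_3=Q^N\nu^{2\kappa}\,dt
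\]
vanish identically along every chain. So do $F_1(P)$ and $A^2-H(P)$.

Let $m$ be an integer, to be chosen large depending on $k$ and $N$. Let $\mathcal F$ consist of the following functionals:
\begin{itemize}
\item $t$, $z$, the $\Theta_d$, the integral $IP$, and all formal derivatives of $P$ and $A$;
\item $I(F_1(P)^2)$ and $I((A^2-H(P))^2)$;
\item the functionals in \eqref{eq:weakhyp} for each of $\omega_1,\omega_2,\omega_3$.
\end{itemize}

For the rest of the section, let $\gamma$ be a chain with units of size at most $g_0$. Let $\eta\colon[0,L]\to\RR^5$ be a unit speed path with $L\le1$ and with the same terminal values for $\mathcal F$. By Lemma~\ref{lem:lift}, it suffices to prove that $D(\eta)\ge D(\gamma)$. All functionals are from now on evaluated along $\eta$, and the constants depend on neither $\gamma$ nor $\eta$. In particular, all polynomial functionals in use are $\lesssim1$.

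Since $B(\eta)\le D(\eta)\le D(\gamma)\lesssim g_0^n$, we may fix $b$ with
\[
B(\eta)<b\lesssim g_0^n.
\]
Thus $b$ is as small as needed, provided that $g_0$ is small.

The test functions $\varphi$ used below satisfy $\abs{\varphi^{(m+1)}}\lesssim b^{-m/4-N'}$, where $N'$ depends on $k$ and $N$ but not on $m$. By Lemma~\ref{lem:weak}, $m$ can be chosen so that all of them satisfy
\begin{equation}\label{eq:weak}
\int\varphi(t)\,\omega_i=\negl,\qquad i=1,2,3.
\end{equation}

\subsection{The arches of a competitor}

Let $f$ and $f_A$ be the profiles of $P$ and $A$. By Lemma~\ref{lem:graph}\ref{it:point}, the values of $P,P',P''$ and $A$ at time $s$ differ negligibly from those of $f,f',f''$ and $f_A$ at $t(s)$. By Lemma~\ref{lem:graph}\ref{it:int} and \eqref{eq:sup},
\begin{equation}\label{eq:crude}
F_1(f)=\negl,\qquad f_A^2=H(f)+\negl.
\end{equation}
Call a component $J$ of $\{\abs f>\eps\}$ \emph{tall} if $\max_J\abs f^{1/n}\ge10\rho$. Every such component lies in $(0,t(L))$, and $\abs f\lesssim\eps$ outside the tall components.

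\begin{lemma}\label{lem:recognition}
For every tall component $J$, there is an arch $q$ with $30\rho\le\abs g\le2\abs J$ whose interval contains $J$, and such that $\abs q=\rho+\negl$ at the endpoints of $J$. On $J$,
\[
f=q^n+\negl,\qquad f'=(q^n)'+\negl,\qquad f_A=q^{n-1}+\negl.
\]
\end{lemma}

\begin{proof}
Let $\varsigma$ be the sign of $f$ on $J$. Let $u_0$ be a maximum point of $p=\abs f^{1/n}$ on $J$, and let $M=p(u_0)\ge10\rho$. By \eqref{eq:crude} and \eqref{eq:parabola}, $p$ differs negligibly in $C^2(J)$ from its second order Taylor polynomial $\hat q$ at $u_0$. Since $p=\rho$ at the endpoints of $J$, this polynomial has the form
\[
\hat q(u)=M\big(1-4(u-u_0)^2/\ell^2\big)\qquad\text{with }\abs J\le\ell\le2\abs J.
\]
As $\Delta'=-2pp'''$, we also have $\Delta=\Delta_0+\negl$ on $J$, where $\Delta_0=16M^2/\ell^2\gtrsim\rho^2$.

The interval $J_0=\{\abs{u-u_0}\le\ell/4\}$ lies in $J$. On $J_0$, the function $f$ is negligibly close to $\varsigma\hat q^n$. By Taylor's theorem, it is also within $C\ell^{k-2}$ of a polynomial of degree less than $k-2$. The function $(1-4v^2)^n$ has positive uniform distance on $[-\frac14,\frac14]$ from all such polynomials. Hence $\eps\le M^n\lesssim\ell^{k-2}+\negl$, which gives $\ell\gtrsim b^{1/4}$.

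Whenever $t\in J_0$, the identities \eqref{eq:identities} give
\[
\hat q(t)^{-n(n-1)}F_2(P)=\Delta_0^{n/2}(1+\negl)-\varsigma(1+\negl).
\]
Let $\varphi_0\ge0$ be a smooth function of integral $1$ supported in $J_0$, obtained by rescaling a fixed function. Then $\int\varphi_0(t)\,dt=1$, and $\int\varphi_0(t)\abs{dt}\lesssim1+b/\ell\lesssim1$. Applying \eqref{eq:weak} to $\omega_1$ and $\varphi=\varphi_0\hat q^{-n(n-1)}$ yields
\[
\abs{\Delta_0^{n/2}-\varsigma}\le(1+\Delta_0^{n/2})\cdot\negl.
\]
Therefore $\varsigma=1$ and $\Delta_0=1+\negl$. In particular $\ell\ge30\rho$.

The two arches with the same zeros as $\hat q$ satisfy $\abs q=\hat q/\sqrt{\Delta_0}$, so both have the required properties with respect to $f$. By \eqref{eq:crude}, $f_A^2=q^{2n-2}+\negl$ on $J$, where $\abs q^{n-1}\gtrsim\eps$. Hence $f_A=\pm\abs q^{n-1}+\negl$ with a constant sign on $J$. Since $n-1$ is odd, one of the two arches has this sign.
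\end{proof}

Let $J_1,\dots,J_l$ be the tall components from left to right, with arches $q_i$ and parameters $(a_i,g_i)$. Then $l\lesssim\rho^{-1}$ and $\sum\abs{g_i}\lesssim1$. Polynomial equations do not exclude arches with $g_i<0$, so these have to be accounted for. Define
\[
(w_i^+,w_i^-)=\begin{cases}(g_i^{2n},0)&\text{if }g_i>0,\\(0,g_i^{2n})&\text{if }g_i<0,\end{cases}
\]
and set $w_0^+=w_{l+1}^-=0$. Define $\Xi_i\in\mathcal V$ by
\begin{equation}\label{eq:Xi}
\Xi_0=0,\qquad\Xi_{i+1}=\Xi_i+\delta_{w_i^+}h-\delta_{w_{i+1}^-}h\quad(0\le i\le l),
\end{equation}
and let $\nu_i(s)=\norm{z(s)-(0,\Xi_i)}$.

\begin{lemma}\label{lem:accounting}
We have $\nu_0(0)=0$ and $\nu_{l+1}(L)\lesssim\eps$. Whenever $t(s)\in J_i$, we have $\abs{\nu(s)-\nu_i(s)}\lesssim\eps$. Moreover,
\begin{equation}\label{eq:bill}
D(\gamma)\le\sum_{i=1}^l\Big(\lambda\int q_i^n\,du+e(w_i^+-w_i^-)\Big)+C\eps.
\end{equation}
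\end{lemma}

\begin{proof}
Let $\theta_d=c_d^{-1}q_i^{2nd-1}$ on each $J_i$, and let $\theta_d=0$ elsewhere. By Lemma~\ref{lem:recognition}, and since $\abs P\lesssim\eps$ when $t$ is outside the tall components,
\[
c_d^{-1}P^{2d-1}A=\theta_d(t)+O(\eps^d),\qquad\text{so}\qquad\Theta_d(s)=\int_0^{t(s)}\theta_d\,du+O(\eps^d).
\]
On the part of its interval outside $J_i$, the arch satisfies $\abs{q_i}^{2nd-1}\lesssim\eps^d$. Hence replacing $J_i$ by the whole interval changes the $i$th integral by $O(\eps^d\abs{g_i})$. By \eqref{eq:R}, the integral over the whole interval is $(w_i^+)^d-(w_i^-)^d$. Recalling that $a_i$ is the right endpoint when $g_i<0$, we obtain for $t(s)\in J_i$ that
\[
\Theta_d(s)-g_i^{2nd}S_d(x)=\sum_{j<i}(w_j^+)^d-\sum_{j\le i}(w_j^-)^d+O(\eps^d).
\]
At these times $\abs A\gtrsim\eps$ and $x(1-x)\gtrsim\rho$, so $\mathbf x=x+\negl$ and $\mathbf g=g_i+\negl$. Comparing with \eqref{eq:Xi} gives $\norm{(0,\Theta-R-\Xi_i)}\lesssim\eps$, and thus $\abs{\nu-\nu_i}\lesssim\eps$.

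Similarly, $\Theta_d(L)=\sum_i\big((w_i^+)^d-(w_i^-)^d\big)+O(\eps^d)$. The terminal values of $\eta$ are those of a chain, so $z(L)=(0,\Theta(L))$, and hence $\nu_{l+1}(L)\lesssim\eps$. Finally,
\[
\int P\,dt=\int f\,du+\negl\le\sum_i\int q_i^n\,du+C\eps,
\]
so \eqref{eq:bill} follows from \eqref{eq:credit}.
\end{proof}

\subsection{Checkpoints}

The bumps may be much shorter than $b$, so the profiles cannot detect them. Instead, we find times near the ends of each arch at which the state $z$ is almost correct. Lemma~\ref{lem:stable} will then be applied between these times.

For $W\subset\RR$, let $D_W=\int_{\{t\in W\}}(1-\dot t)\,ds$. Set $\delta=\rho/(32\kappa)$.

\begin{lemma}\label{lem:window}
Let $W\subset\{2\rho\le\abs{q_i}\le3\rho\}$ be an open interval of length $\delta$. Then there is a time $s$ such that $t(s)$ lies in the middle three fifths of $W$, and
\[
\nu_i(s)\lesssim b^{1/(4\kappa)}D_W+\eps.
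\]
\end{lemma}

\begin{proof}
Let $\tilde Q=4n^2q_i^{3n-2}/g_i$, which is the value of $Q$ on the exact arch. When $t\in W$, Lemma~\ref{lem:recognition} shows that $\varpi=(Q/\tilde Q(t))^N$ lies in $[\frac12,2]$. Let $\varphi_0\colon\RR\to[0,1]$ be a rescaled smooth unimodal function that equals $1$ on the middle fifth of $W$ and is supported in the middle three fifths. Applying \eqref{eq:weak} to $\omega_3$ and $\varphi=\varphi_0\tilde Q^{-N}$ gives
\[
\int\varphi_0(t)\,\varpi\nu^{2\kappa}\,dt\lesssim\eps^{2\kappa+1}.
\]
The function $\varphi_0$ is an average of the indicator functions of its superlevel sets. Hence the same upper bound holds with $\varphi_0$ replaced by the indicator function of some closed interval $U$ between the middle fifth and the middle three fifths of $W$.

Let $\bar\nu$ be the maximum of $\nu$ over $\{t\in U\}$. The backward variation on this set is at most $b_W=\min(b,D_W)$. Therefore
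\begin{equation}\label{eq:forward}
\int_{\{t\in U\}}\nu^{2\kappa}\,\dot t^+\,ds\lesssim\bar\nu^{2\kappa}b_W+\eps^{2\kappa+1}.
\end{equation}

We claim that $\bar\nu\lesssim D_W+\eps$. Suppose instead that $\bar\nu\ge C_1(D_W+\eps)$ for a large constant $C_1$, and let $\nu(s_0)=\bar\nu$ with $t(s_0)\in U$. Assume that $t(s_0)$ is in the left half of $U$; the other case is symmetric under reversal of time. For a small constant $c>0$, follow $\eta$ from $s_0$ until either time $c\bar\nu$ has elapsed or the clock has advanced by $\delta/20$.

By \eqref{eq:order}, the clock stays in $W$ during this period. By \eqref{eq:lip} and Lemma~\ref{lem:accounting}, we have $\nu\ge\bar\nu/2$ throughout. The slack of the period is at most $D_W$, so the clock advances by at least $\min(c\bar\nu/2,\delta/20)$, and the levels so crossed belong to $U$. Since $\bar\nu\ge\eps$, the estimate \eqref{eq:forward} gives
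\[
\min(c\bar\nu/2,\delta/20)\lesssim b_W+\eps.
\]
But $\delta\gtrsim b^{1/4}$ is much larger than $b+\eps$. Hence $\bar\nu\lesssim D_W+\eps$, which is a contradiction when $C_1$ is large.

Every level in $U$ is crossed, so \eqref{eq:forward} also gives
\[
\delta\min_{\{t\in U\}}\nu^{2\kappa}\lesssim(D_W+\eps)^{2\kappa}b+\eps^{2\kappa+1}.
\]
Since $b/\delta\lesssim b^{1/2}$ and $\abs{\nu-\nu_i}\lesssim\eps$, the lemma follows.
\end{proof}

The error in Lemma~\ref{lem:window} has to be paid for by slack that is not used elsewhere. This is arranged by a pigeonhole argument. Let $\chi_i$ be the cutoff function of the arch $q_i$.

\begin{lemma}\label{lem:checkpoints}
There are times $0<s_1^-<s_1^+<\dots<s_l^-<s_l^+<L$ such that for each $i$, the interval $[s_i^-,s_i^+]$ contains every time at which $t\in\supp\chi_i$, and
\[
\nu_i(s_i^-)+\nu_i(s_i^+)\lesssim b^{1/(8\kappa)}E_i+\eps,\qquad\text{where }E_i=\int_{s_i^-}^{s_i^+}(1-\dot t)\,\mathbf 1_{\{\chi_i(t)=0\}}\,ds.
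\]
\end{lemma}

\begin{proof}
The set $\{2\rho\le\abs{q_i}\le3\rho\}$ consists of two intervals, each of length at least $\rho$. In the left one, choose consecutive open intervals $W_1,\dots,W_{32\kappa}$ of length $\delta$, numbered from right to left. Let
\[
\Sigma_j=\eps+D_{W_1}+\dots+D_{W_j},\qquad\text{so that }\eps\le\Sigma_j\le3.
\]
If $\Sigma_{j+1}>b^{-1/(8\kappa)}\Sigma_j$ for all $0\le j<32\kappa$, then $\Sigma_{32\kappa}>b^{-4}\eps=b^{-1}$, which is false. Hence $D_{W_{j+1}}\le b^{-1/(8\kappa)}\Sigma_j$ for some $j$. Lemma~\ref{lem:window} applied to $W_{j+1}$ gives a time $s_i^-$ with
\[
\nu_i(s_i^-)\lesssim b^{1/(8\kappa)}(D_{W_1}+\dots+D_{W_j})+\eps.
\]
Choose $s_i^+$ symmetrically on the right side.

The value $t(s_i^-)$ is at distance at least $\delta/5>b$ from $W_1,\dots,W_j$ and from $\supp\chi_i$, and likewise on the right. By \eqref{eq:order}, all the times at which $t$ lies in these sets belong to $[s_i^-,s_i^+]$. As $\chi_i$ vanishes on the windows, the estimate follows. The values $t(s_i^\pm)$ lie in $J_i$ at distance at least $\rho/2$ from its endpoints, so \eqref{eq:order} also gives the ordering of the times.
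\end{proof}

\subsection{Comparison of lengths}

\begin{proof}[Proof of Theorem~\ref{thm:chains}]
Let $\eta_i$ be the restriction of $\eta$ to $[s_i^-,s_i^+]$. We apply Lemma~\ref{lem:calibration} to $\eta_i$, with the arch $q=q_i$, the slope $\sigma=(\sigma_1,\sigma_2,\sigma_3)$, and $X=(y_1,y_2,r)$.

By Lemma~\ref{lem:checkpoints}, the integrals in \eqref{eq:calhyp} may be taken over all of $\eta$. For the components $y_1$ and $y_2$, the hypothesis \eqref{eq:calhyp} follows from Lemma~\ref{lem:recognition} by the same integration by parts as in \eqref{eq:parts}. For the component $r$, apply \eqref{eq:weak} to $\omega_2$ and $\varphi=\beta_3q^{-n(n-1)}$. This gives
\[
\int\beta_3(t)\Big(\frac A{q(t)^{n-1}}\Big)^n\big(dr-P\pi(\mathbf x)\,dt\big)=\negl.
\]
When $t\in\supp\beta_3$, the middle factor is $1+\negl$, and $P\pi(\mathbf x)=\sigma_3(t)+\negl$. Since $r$ and $t$ have total variation at most $1$, we get $\int\beta_3(t)\,dr=\int\beta_3\sigma_3\,du+\negl$, as required.

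The slopes $\sigma$ are bounded, so $\alpha\ge c$ for a constant $c\in(0,\frac12]$. Where $\chi_i(t)=0$, we have $\varrho=1-\dot t\ge\dot t^-+\frac12(1-\dot t)$. Thus Lemma~\ref{lem:calibration} and \eqref{eq:archslack} give
\begin{equation}\label{eq:onarch}
D(\eta_i)\ge\lambda\int q_i^n\,du+cB(\eta_i)+\tfrac12E_i-C\eps.
\end{equation}

Set $s_0^+=0$ and $s_{l+1}^-=L$. For $0\le i\le l$, let $\eta_i'$ be the restriction of $\eta$ to $[s_i^+,s_{i+1}^-]$. Projection to the $(t,y_0)$-plane preserves $B$ and does not increase $D$. By Lemma~\ref{lem:stable} and \eqref{eq:Xi},
\begin{equation}\label{eq:offarch}
D(\eta_i')\ge e(w_i^+-w_{i+1}^-)+\tfrac12B(\eta_i')-C\big(\nu_i(s_i^+)+\nu_{i+1}(s_{i+1}^-)\big).
\end{equation}

Now sum \eqref{eq:onarch} and \eqref{eq:offarch} over $i$. By Lemmas~\ref{lem:accounting} and~\ref{lem:checkpoints},
\[
D(\eta)\ge D(\gamma)+cB(\eta)+\Big(\tfrac12-Cb^{1/(8\kappa)}\Big)\sum_iE_i-C(l+1)\eps.
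\]
The coefficient of the sum is positive for small $b$, and $(l+1)\eps\lesssim\eps/\rho\le b^2$. Hence $D(\eta)\ge D(\gamma)+cB(\eta)-Cb^2$ for every sufficiently small $b>B(\eta)$. Letting $b\downarrow B(\eta)$ yields
\[
D(\eta)\ge D(\gamma)+cB(\eta)-CB(\eta)^2.
\]
Since $B(\eta)\lesssim g_0^n$, this is at least $D(\gamma)$ when $g_0$ is small.
\end{proof}

\section{Prescribing the singular set}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ and $g_0$ be given by Theorem~\ref{thm:chains}. If $K$ is empty, a line segment suffices, so assume that it is not.

In each component of $[0,1]\setminus K$, and for each of its endpoints that belongs to $K$, choose a sequence of closed intervals converging to that endpoint. Choose all these intervals $U_j$ pairwise disjoint, and with
\[
0<\abs{U_j}\le\min\big(g_0,\operatorname{dist}(U_j,K)\big).
\]
The family is locally finite outside $K$. Since $K$ is nowhere dense, every neighborhood of a point of $K$ contains infinitely many of the intervals.

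The length of the unit of size $g$ is continuous in $g$, is at least $g$, and tends to $0$ with $g$. Hence there is a unit of size at most $g_0$ and length $\abs{U_j}$. Let $v\colon[0,1]\to\RR^5$ be the unit speed velocity of this unit on each $U_j$, and let $v=\partial_t$ elsewhere. Then $v$ is the velocity of a chain. By Theorem~\ref{thm:chains}, its lift $\gamma$ is a geodesic in $G$, and the left-trivialized derivative of $\gamma$ equals $v$ almost everywhere.

The velocity of a unit is continuous and equals $\partial_t$ at both ends. Thus $v$ is continuous outside $K$, and $\gamma$ is $C^1$ there. Dilations do not change directions, so there is a fixed $c>0$ such that every $U_j$ contains an open set on which $\abs{v-\partial_t}>2c$. It also contains an open set on which $\abs{v-\partial_t}<c$. Hence the essential oscillation of $v$ at every point of $K$ is at least $c$.

It remains to check differentiability at a point $s\in K$. In a unit of size $g$, the arch has slope $\lesssim g$ and the bump has length $\lesssim g^2$. Therefore $\int_{U_j}\abs{v-\partial_t}\lesssim\abs{U_j}^2$. Every $U_j$ that meets $[s-\tau,s+\tau]$ has length at most $\tau$, so
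\[
\int_{[s-\tau,s+\tau]\cap[0,1]}\abs{v-\partial_t}\lesssim\tau^2.
\]
Consequently $\gamma$ is differentiable at $s$, with left-trivialized derivative $v(s)=\partial_t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The singular set is closed by definition. Carnot groups are real-analytic, so it is nowhere dense by \cite{Sus}. The converse is Theorem~\ref{thm:main}, and the last claim follows by taking $K$ to be a Cantor set of large measure.
\end{proof}

\begin{thebibliography}{CJM+25}

\bibitem[AS15]{AS} A.~A. Ardentov and Yu.~L. Sachkov, \emph{Cut time in sub-Riemannian problem on Engel group}, ESAIM Control Optim. Calc. Var. \textbf{21} (2015).

\bibitem[BCJ+20]{BCJPS} D.~Barilari, Y.~Chitour, F.~Jean, D.~Prandi, and M.~Sigalotti, \emph{On the regularity of abnormal minimizers for rank 2 sub-Riemannian structures}, J. Math. Pures Appl. \textbf{133} (2020).

\bibitem[BFPR22]{BFPR} A.~Belotto da Silva, A.~Figalli, A.~Parusi\'nski, and L.~Rifford, \emph{Strong Sard conjecture and regularity of singular minimizing geodesics for analytic sub-Riemannian structures in dimension 3}, Invent. Math. \textbf{229} (2022).

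\bibitem[CLN26]{CLN} N.~Cavallucci, E.~Le Donne, and S.~Nicolussi Golo, \emph{Carnot geodesics with H\"older controls}, arXiv:2610.38481.

\bibitem[Che57]{Chen} K.-T. Chen, \emph{Integration of paths, geometric invariants and a generalized Baker--Hausdorff formula}, Ann. of Math. \textbf{65} (1957).

\bibitem[CJM+25]{CJMRSSS} Y.~Chitour, F.~Jean, R.~Monti, L.~Rifford, L.~Sacchelli, M.~Sigalotti, and A.~Socionovo, \emph{Not all sub-Riemannian minimizing geodesics are smooth}, preprint, 2025.

\bibitem[FS90]{FS} R.~T. Farouki and T.~Sakkalis, \emph{Pythagorean hodographs}, IBM J. Res. Develop. \textbf{34} (1990).

\bibitem[Hak19]{Hak} E.~Hakavuori, \emph{Infinite geodesics and isometric embeddings in Carnot groups of step 2}, arXiv:1905.03214.

\bibitem[HL16]{HL16} E.~Hakavuori and E.~Le Donne, \emph{Non-minimality of corners in subriemannian geometry}, Invent. Math. \textbf{206} (2016).

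\bibitem[HL23]{HL23} E.~Hakavuori and E.~Le Donne, \emph{Blowups and blowdowns of geodesics in Carnot groups}, J. Differential Geom. \textbf{123} (2023).

\bibitem[Kis03]{Kis} I.~Kishimoto, \emph{Geodesics and isometries of Carnot groups}, J. Math. Kyoto Univ. \textbf{43} (2003).

\bibitem[LS95]{LS} W.~Liu and H.~J. Sussmann, \emph{Shortest paths for sub-Riemannian metrics on rank-two distributions}, Mem. Amer. Math. Soc. \textbf{118} (1995).

\bibitem[Mon94]{Mon94} R.~Montgomery, \emph{Abnormal minimizers}, SIAM J. Control Optim. \textbf{32} (1994).

\bibitem[Mon02]{Mon} R.~Montgomery, \emph{A tour of subriemannian geometries, their geodesics and applications}, Mathematical Surveys and Monographs, vol.~91, American Mathematical Society, 2002.

\bibitem[MPV18]{MPV} R.~Monti, A.~Pigati, and D.~Vittone, \emph{Existence of tangent lines to Carnot--Carath\'eodory geodesics}, Calc. Var. Partial Differential Equations \textbf{57} (2018).

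\bibitem[Ree58]{Ree} R.~Ree, \emph{Lie elements and an algebra associated with shuffles}, Ann. of Math. \textbf{68} (1958).

\bibitem[RSS26]{RSS} T.~Rossi, A.~J.~A. Schiavoni Piazza, and A.~Socionovo, \emph{Interior singularity and branching of geodesics in real-analytic sub-Riemannian manifolds}, arXiv:2603.23068.

\bibitem[Sus14]{Sus} H.~J. Sussmann, \emph{A regularity theorem for minimizers of real-analytic subriemannian metrics}, 53rd IEEE Conference on Decision and Control, 2014.

\end{thebibliography}

\end{document}
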